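# Heat conduction in three-dimensional harmonic crystals with random masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the stationary heat current through an unpinned harmonic crystal of side $N$ with random masses, attached to Langevin baths on two free faces. Kinetic theory predicts that the conductivity diverges like $N^{1/4}$ (Chaudhuri et al., 2010). We prove this prediction, with upper and lower bounds that match up to constants, when each site also carries a side atom of random frequency. The side atoms may be arbitrarily light and their low-frequency resonances may be rare to any prescribed polynomial order, so the exponent is set by Rayleigh scattering. Without side atoms, we obtain the same order for the part of the conductivity carried by frequencies below $N^{-\varepsilon}$, for every small $\varepsilon>0$. The higher frequencies of that model remain open.

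## 1. Introduction

Harmonic crystals with random masses are the basic model of heat conduction in an isotopically disordered insulator, and a standard test case for Fourier's law. See Bonetto, Lebowitz and Rey-Bellet (2000) for a survey. The law asserts that the conductivity $\kappa_N$ of a sample of length $N$ has a finite positive limit. In a perfect crystal phonons move freely and $\kappa_N$ is of order $N$ (Rieder, Lebowitz and Lieb, 1967). Disorder scatters phonons, but it scatters long waves very weakly, and the resulting order of $\kappa_N$ is a delicate question.

In one dimension the answer is known. Following Rubin and Greer (1971) and Casher and Lebowitz (1971), Verheggen (1979) obtained the order $N^{1/2}$ for the Rubin–Greer model, and Ajanki and Huveneers (2011) obtained $N^{-1/2}$ for fixed ends. Both proofs use products of $2\times2$ transfer matrices.

In three dimensions a phonon of frequency $\omega$ has Rayleigh mean free path $\omega^{-4}$. Chaudhuri, Kundu, Roy, Dhar, Lebowitz and Spohn (2010, eq. (16)) argued that frequencies below $N^{-1/4}$ are ballistic and all others are at most diffusive. For free faces this gives $\kappa_N\asymp N^{1/4}$. The upper bound is the harder half of this prediction. It requires control of waves that scatter a polynomial number of times in $N$, and also of frequencies of order one, where there is no small parameter.

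In this paper, we contribute to this problem in two ways. First, we prove the Drude upper bound on the transmission, with no logarithmic loss, for all frequencies between $N^{-1/4}$ and $N^{-\varepsilon}$. This holds for any nondegenerate mass distribution with compact support in $(0,\infty)$, including binary mixtures. Second, we show that arbitrarily light side atoms make the higher frequencies negligible without disturbing the first bound. Together these results give $\kappa_N\asymp N^{1/4}$. To our knowledge, no earlier work determines this exponent for a three-dimensional disordered crystal with Hamiltonian bulk dynamics.

### 1.1. Relationship to the literature

Lukkarinen and Spohn (2007) derived the phonon Boltzmann equation for weak mass disorder, which describes a bounded number of collisions. Bernardin (2008) bounded the conductivity of disordered lattices with noise in the bulk. His upper bound diverges as the noise is removed.

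More is known for the Anderson model. Erdős, Salmhofer and Yau (2008) and Black, Drogin and Hernández (2025) proved diffusion beyond the kinetic time. Recent preprints establish absolutely continuous spectrum at weak disorder in dimension three (OpenAI, 2026a), pure point spectrum in dimension two (OpenAI, 2026b), finite-volume local laws (arXiv:2612.36895), and diffusion at fixed weak disorder (arXiv:2612.44282). None of these results is used here, and we claim no novelty for weak-disorder local laws as such. The heat problem needs estimates that are uniform down to the acoustic edge, in a sample with dissipative faces, and it also needs the strongly scattered frequencies.

Our proof borrows several ideas. The reference medium comes from the coherent potential approximation of Soven (1967) and Taylor (1967). The identification of Cauchy disorder with absorption is due to Lloyd (1969); see also Sabot (2026). The comparison of energy forms adapts the martingale analysis of randomized Gaussian elimination by Kyng and Sachdeva (2016). Very high frequencies are treated by the fractional moment method of Aizenman and Molchanov (1993).

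## 2. Methodology

Consider $\Lambda=\{1,\dots,N\}\times(\mathbb Z/N\mathbb Z)^2$, with faces $\partial_L=\{x_1=1\}$ and $\partial_R=\{x_1=N\}$, and put $\partial=\partial_L\cup\partial_R$. Site $x$ carries a host atom with mass $m_x$ and scalar displacement $q_x$. It also carries a side atom with mass $\mu_x$, displacement $w_x$ and natural frequency $\Omega_x$. The energy is

$$
\frac12\sum_x\big\{m_x\dot q_x^2+\mu_x\dot w_x^2+\mu_x\Omega_x^2(w_x-q_x)^2\big\}+\frac12\sum_{\{x,y\}:\,x\sim y}(q_x-q_y)^2 .
$$

The host atoms on $\partial_L$ and $\partial_R$ are coupled to Langevin baths with friction $\gamma>0$ and temperatures $\Theta_L\ne\Theta_R$.

Let $H\ge 0$ be the graph Laplacian of $\Lambda$. For a potential $V$ with $\operatorname{Im}V\ge0$, define the complex symmetric matrix

$$
G=G[V]=(H-V-i\gamma\omega1_\partial)^{-1}.
$$

Eliminating the side atoms at frequency $\omega$ gives the real potential

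$$
V_x=\omega^2(m_x+\xi_x),\qquad \xi_x=\frac{\mu_x\Omega_x^2}{\Omega_x^2-\omega^2}. \tag{2.1}
$$

For almost every $\omega$, the inverse exists almost surely. The stationary current per unit area is (Casher and Lebowitz, 1971; Chaudhuri et al., 2010, eqs. (6)–(7))

$$
J_N=\frac{\Theta_L-\Theta_R}{2\pi N^2}\int_0^\infty\mathcal T(\omega)\,d\omega,\qquad
\mathcal T(\omega)=4\gamma^2\omega^2\sum_{a\in\partial_L,\,b\in\partial_R}|G_{ab}|^2 .
$$

We wish to find the order of the mean conductivity

$$
\kappa_N=\frac{N\,\mathbb E J_N}{\Theta_L-\Theta_R}=\frac1{2\pi N}\int_0^\infty\mathbb E\mathcal T(\omega)\,d\omega .
$$

Our approach starts from an absorbing medium and inserts the true potential one site at a time. At each stage, the intensities $|G_{ab}|^2$ define a resistor network on the sites that still absorb. An exact leave-one-out identity shows that inserting a site eliminates one node of this network, up to an error that is linear in the scattering amplitude of that site. The error has mean zero for a Cauchy potential, and nearly zero for a weak potential in a suitably chosen medium. We can therefore accumulate the errors as a martingale.

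## 3. Asymptotic theory

In this section, we state the order of the conductivity and then describe the contribution of each frequency range.

### 3.1. Order of the conductivity

We work under the following conditions.

**Assumption.**

**(i)** The variables $m_x,\mu_x,\Omega_x$, $x\in\Lambda$, are mutually independent, and their laws do not depend on $x$ or $N$.

**(ii)** $0<m_-\le m_x\le m_+<\infty$.

**(iii)** $\mu_x$ is uniform on $(0,\mu_*)$ for some $\mu_*>0$.

**(iv)** $\Omega_x$ has a positive continuous density on $(0,\infty)$, which equals $c_0\Omega^\beta$ near zero for some $\beta>2$.

Assumption (ii) allows discrete laws and does not require weak disorder. In Assumption (iii), $\mu_*$ may be arbitrarily small. In Assumption (iv), $\beta$ may be arbitrarily large. The kinetic rate of resonant scattering is of order $\omega^{\beta+2}$, so $\beta>2$ makes it negligible against the Rayleigh rate $\omega^4$. The value $\beta=4$ corresponds to the density of quasi-localized modes observed in model glasses (Lerner, Düring and Bouchbinder, 2016).

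**Theorem 1.** *Under Assumptions (i)–(iv), there are constants $0<c<C<\infty$ such that, for all large $N$,*

$$
cN^{1/4}\le\kappa_N\le CN^{1/4}.
$$

Equivalently, the mean current per unit area has exact order $N^{-3/4}$. All parameters of the crystal are fixed as $N\to\infty$.

### 3.2. Transmission by frequency

Theorem 1 follows from the next result.

**Theorem 2.** *Under Assumptions (i)–(iv), the following bounds hold for all large $N$.*

**(i)** *For $0<s\le1$,*
$$
\int_0^s\mathbb E\mathcal T(\omega)\,d\omega\lesssim N^2s^3+N .
$$

**(ii)** *Fix $\varepsilon\in(0,1/4)$. For almost every $\omega$, with constants independent of $\omega$,*
$$
\mathbb E\mathcal T(\omega)\lesssim N\omega^{-2}\quad\text{if }N^{-1/4}\le\omega\le N^{-\varepsilon},
$$
$$
\mathbb E\mathcal T(\omega)\gtrsim N^2\omega^2\quad\text{if }N^{-1/4}\le\omega\le2N^{-1/4}.
$$

**(iii)** *For $0<s\le1$,*
$$
\int_s^\infty\mathbb E\mathcal T(\omega)\,d\omega\lesssim N(\log N)^4s^{-2\beta-6}.
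$$

The upper bound in (ii) is the Drude value. It equals the number $N^2\omega^2$ of propagating channels, multiplied by the ratio of the mean free path $\omega^{-4}$ to the length $N$. Part (iii) is crude in $s$ but nearly Ohmic in $N$, which is all that is needed. It is the only part that requires side atoms.

## 4. Crystals without side atoms

Parts (i) and (ii) of Theorem 2 also apply to the bare crystal.

**Corollary 1.** *Suppose that there are no side atoms, and that the masses are independent, identically distributed, nonconstant and satisfy Assumption (ii). Then, for every $\varepsilon\in(0,1/4)$,*

$$
\frac1{2\pi N}\int_0^{N^{-\varepsilon}}\mathbb E\mathcal T(\omega)\,d\omega\asymp N^{1/4}.
$$

We do not prove the upper bound on the full conductivity of the bare crystal. Corollary 1 reduces it to showing that frequencies above $N^{-\varepsilon}$ contribute $O(N^{1/4})$, for a single, arbitrarily small $\varepsilon>0$.

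## Appendix A. Mathematical appendix

**Notation.** We write $U\lesssim U'$ if $U\le CU'$ with $C$ independent of $N$ and $\omega$. We write $U\prec U'$ if, for all $\eta,D>0$ and large $N$, the bound $|U|\le N^\eta U'$ holds with probability at least $1-N^{-D}$, simultaneously in all indices and test functions. A quantity is *negligible* if it is $O(N^{-D})$ for every $D$. The symbol $\circ$ denotes the entrywise product, and $\|\cdot\|$ the Euclidean or operator norm.

Let $\chi$ be the function of $x_1$ that equals $1$ for $x_1\le N/3$, equals $0$ for $x_1\ge2N/3$, and is linear in between. Let $\mathsf C(\zeta)$ be the Cauchy law with center $\operatorname{Re}\zeta$ and scale $\operatorname{Im}\zeta$. For real $\zeta$ it is a point mass.

Each site with $\operatorname{Im}V_x>0$ carries a *contact* $x$ of weight $\Gamma_x=\operatorname{Im}V_x$. Each site of $\partial$ carries a separate bath contact of weight $\gamma\omega$. Entries of $G$ indexed by contacts are evaluated at their sites. Put $T_{ab}=|G_{ab}|^2$ and $\nu_x=\operatorname{Im}G_{xx}$. The resolvent identity gives

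$$
\operatorname{Im}G=G\Gamma G^*,\qquad \sum_a\Gamma_aT_{xa}=\nu_x . \tag{A.1}
$$

Thus, with $K_{ab}=\sqrt{\Gamma_a}\,G_{ab}\sqrt{\Gamma_b}$, the matrix $S=1+2iK$ is symmetric and unitary. In particular $\|K\|\le1$ and $\mathcal T\le N^2$. For a real function $f$ on the contacts, define

$$
e_x(f)=\sum_a\Gamma_aT_{xa}(f_a-f_x)^2,\qquad
\mathcal E(f)=\frac12\sum_x\Gamma_xe_x(f)=\frac12\|[K,f]\|_{\rm HS}^2 .
$$

If $f$ depends only on the site, then

$$
\mathcal E(f)=\tfrac12\|\Gamma^{1/2}G[f,H]G\Gamma^{1/2}\|_{\rm HS}^2. \tag{A.2}
$$

We also use Caccioppoli's inequality. Let $\psi=G\delta_a$, and let $\phi$ be a cutoff with Lipschitz constant $O(s)$. Suppose its support and the neighbors of its support lie in a set $\mathcal B$ that avoids $\partial$ and on which $|V|\lesssim s^2$. Testing the equation with $\phi^2\psi$ gives

$$
\|\phi\nabla\psi\|^2\lesssim s^2\|1_{\mathcal B}\psi\|^2+|G_{aa}|1_{\mathcal B}(a). \tag{A.3}
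$$

### A.1. Proof of Theorem 1

Take $\varepsilon=1/(10\beta+30)$ and split the frequency integral at $N^{-1/4}$ and $N^{-\varepsilon}$. By Theorem 2, the three pieces are $O(N^{5/4})$, $O(N^{5/4})$ and $O(N^{6/5}\log^4N)$. The interval $[N^{-1/4},2N^{-1/4}]$ contributes at least $cN^{5/4}$. ∎

### A.2. Proof of Theorem 2

#### A.2.1. Proof of (i)

Since $\mathcal T\le N^2$, it suffices to show $\mathbb E\int_{s/2}^s\mathcal T\lesssim N^2s^3$ for $30/N\le s\le1$.

Let $\mathcal B=\{|x_1-N/2|\le5/s\}$. Remove the side atoms in $\mathcal B$ with $\Omega_x<2s$. Their expected number is $O(N^2s^\beta)=O(N^2s^2)$. Each removal changes the transmission block of $S$, which is a contraction, by rank at most one. It therefore changes $\mathcal T$ by at most $4$. After the removals, $|V_x|\lesssim s^2$ on $\mathcal B$.

Let $\psi=G\delta_a$ with $a\in\partial_L$. Let $\phi$ rise linearly from $0$ to $1$ across $|x_1-N/2|\le1/s$. The equation for $\psi$ and (A.3) give

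$$
\gamma\omega\|1_{\partial_R}\psi\|^2=|\operatorname{Im}\langle\phi\psi,H\psi\rangle|\lesssim s^2\|1_{\mathcal B}\psi\|^2 .
$$

Summing over $a$ and using (A.1), we get $\mathcal T\lesssim s^2\sum_{x\in\mathcal B}\nu_x$.

As a function of complex frequency, $\omega G_{xx}(\omega)$ maps the upper half-plane to itself. Its Herglotz representation gives

$$
s^{-1}\int_{s/2}^s\nu_x\,d\omega\lesssim G_{xx}(is)-G_{xx}(2is).
$$

The entries of $G(is)$ and $G(2is)$ are nonnegative. They are bounded by those of $(H+m_-s^2)^{-1}$, and hence by $Ce^{-cs|x-y|}/(1+|x-y|)$. The inverses of these two matrices differ by a diagonal matrix bounded by $C(s^2+s1_\partial)$. Since $\mathcal B$ is at distance at least $cN$ from $\partial$, the resolvent identity shows that the right side is $O(s)$.

Therefore $\int_{s/2}^s\mathcal T\lesssim s^4|\mathcal B|\lesssim N^2s^3$ for the modified crystal. ∎

#### A.2.2. Proof of (ii)

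Let $\zeta_x$ be independent copies of the variable in Lemma 3(a), and put $V_x^\sharp=\omega^2(m_x+\zeta_x)$ and $G^\sharp=G[V^\sharp]$. Write $G_{LR}$ for the $\partial_L\times\partial_R$ block. By Lemma 2 and Jensen's inequality,

$$
4\|\gamma\omega\,\mathbb EG^\sharp_{LR}\|_{\rm HS}^2\le\mathbb E\mathcal T\le4\,\mathbb E\mathcal E^\sharp(\chi). \tag{A.4}
$$

The set $X=\{x:\operatorname{Im}V^\sharp_x>0\}$ contains each site independently, with probability $q\lesssim\omega^{\beta+1}$. Given $X$, the other values of $V^\sharp$ are independent, real and $O(\omega^2)$. They have mean $\omega^2M$ and variance $\sigma^2$, where $M\asymp1$ and $\sigma\asymp\omega^2$.

Let $g_0$ be the diagonal Green function of $\mathbb Z^3$ at zero energy, and define

$$
\ell=\omega^{-4},\quad g_*=g_0+\frac{i\omega\sqrt M}{4\pi},\quad z=\omega^2M+\sigma^2g_*,\quad g=G[z],\quad W_x=\omega^2M+\sigma^2g_{xx}. \tag{A.5}
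$$

Note that $\ell\le N$. Since $\omega\le N^{-\varepsilon}$, any positive power of $\omega$ absorbs the losses hidden in $\prec$.

Start with the potential equal to $V^\sharp$ on $X$ and to $W$ on $A_0=\Lambda\setminus X$. Call its Green function $G^0$. At step $k$, choose $x_k$ uniformly from $A_k$, replace $W_{x_k}$ by $V^\sharp_{x_k}$, and put $A_{k+1}=A_k\setminus\{x_k\}$. The process ends at $G^\sharp$. We condition on the initial potential, which satisfies Lemma 5, and we often omit the index $k$.

In Steps 1–4, test functions $f\in\mathbb R^{A_0}$ are extended by zero to the bath contacts and to $X$. Define the quadratic forms

$$
Z_k(f)=\mathcal E_{k+1}(f)-\min_{f_{x_k}}\mathcal E_k(f).
$$

The form $Z_k$ depends only on $f|_{A_{k+1}}$. By induction,

$$
\mathcal E_k(f)=\min_{f|_{A_0\setminus A_k}}\Big\{\mathcal E_0(f)+\sum_{j<k}Z_j(f)\Big\}. \tag{A.6}
$$

Let $\theta\in(0,1)$ be as in Lemma 5, and put $\alpha=\theta/8$. Stop the process when one of the following conditions first fails:

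- **(H1)** $\max_{a,b}|G_{ab}-g_{ab}|\le\omega^{1+2\alpha}$.
- **(H2)** $F:=\max_a\sum_{b\in A}T_{ab}^2\le\omega^{-2+6\alpha}$.
- **(H3)** $\omega^4\|(G\circ G)_{A\times A}\|\le\omega^\alpha$.
- **(H4)** $|\sum_{j<k}Z_j(f)|\le\omega^\alpha\mathcal E_0(f)$ for all $f$.

They hold initially. We will improve each bound by a power of $\omega$, up to and including the stopping step. It follows that stopping has negligible probability.

When $x$ is chosen, $G$ changes by $t\psi\psi^{\mathsf T}$, where $\psi=G\delta_x$, $t=u/(1-uG_{xx})$ and $u=V^\sharp_x-W_x$. Before stopping, Lemma 4(a), (H1) and (A.1) give, for all sites $a,b$ and all $x\in A$,

$$
|G_{ab}|\lesssim1,\qquad |t|\lesssim\omega^2,\qquad \omega\lesssim\nu_a\prec\omega,\qquad\omega^5\lesssim\Gamma_x\prec\omega^5,
$$
$$
\sum_{x\in A}T_{ax}\prec\omega^{-4},\qquad\|G_{A\times A}\|\lesssim\omega^{-5},\qquad\sum_{x\in A}e_x(f)\lesssim\omega^{-5}\mathcal E(f).
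$$

Since $\mathbb Eu=-\sigma^2g_{xx}$, the conditional mean of $t$ is

$$
\tau_x=\sigma^2(G_{xx}-g_{xx})+O(\omega^6)=O(\omega^{5+2\alpha}). \tag{A.7}
$$

The mean increment of $G$ is $B/|A|$, where $B=G\operatorname{diag}(\tau1_A)G$. It satisfies

$$
|B_{ab}|\prec\omega^{-4}\max_{x\in A}|\tau_x|\lesssim\omega^{1+2\alpha},\qquad\|1_AB\delta_a\|\prec\omega^{-2+2\alpha}. \tag{A.8}
$$

Because $\sum_k|A_k|^{-1}\lesssim\log N$, summing mean increments costs only a logarithm.

We use the matrix Freedman inequality (Tropp, 2011). For an $n_1\times n_2$ matrix martingale with increments at most $v$ and both predictable variations at most $w^2$, the probability that its norm ever exceeds $y$ is at most $(n_1+n_2)\exp\{-y^2/(2w^2+2vy/3)\}$. It has the following consequence.

**(F)** Suppose that, when $x$ is chosen, an increment $Y$ satisfies $YY^*\le P_x$ and $Y^*Y\le P'_x$ for predictable $P_x,P_x'$. If $\sum_{x\in A}P_x$ and $\sum_{x\in A}P'_x$ have norm at most $v^2$, then the sum of the centered increments is $\prec v$.

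**Step 1: improvement of (H4).** For contacts $a\ne x$, let $\pi_a$ be the probability vector proportional to $\Gamma_aT_{xa}$. Its normalizing constant is $\nu_x-\Gamma_xT_{xx}\gtrsim\omega$. The minimizing value of $f_x$ is $\bar f=\sum_a\pi_af_a$. At this value the last term in Lemma 1 vanishes, so

$$
Z(f)=\operatorname{Im}(t\,\varphi^{\mathsf T}\bar S\varphi),\qquad
\varphi_a=\sqrt{\Gamma_a}\,G_{ax}(f_a-\bar f)1_{a\ne x},\qquad\|\varphi\|^2\le e_x(f).
$$

By (A.6) and (H4), $\mathcal E_k\le2\mathcal E_0$. With (A.7), the mean increments therefore sum to a form $\prec\omega^{2\alpha}\mathcal E_0$.

For the centered part, let $\|\cdot\|_*$ be the norm dual to $\mathcal E_0^{1/2}$. Polarization gives

$$
Z(f,f')=\operatorname{Im}\Big\{t\sum_{a\ne x}w_a(f'_a-\bar f')\Big\},\qquad w_a=\sqrt{\Gamma_a}\,G_{ax}(\bar S\varphi)_a .
$$

We have $\|w\|_1^2\le\nu_xe_x(f)$ and $\|1_A\pi\|^2\prec\omega^8F$. Lemma 5(c) then yields

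$$
\|Z(f,\cdot)\|_*^2\prec\omega^{5+6\alpha}e_x(f)+\omega^3\sum_{a\in A}T_{xa}|(\bar S\varphi)_a|^2 .
$$

Write $\bar S\varphi=\varphi-2i\bar K\varphi$. We have $\|\bar K\varphi\|\le\|\varphi\|$ and $|(\bar K\varphi)_a|^2\le\Gamma_a\nu_a\|\varphi\|^2$. By the Cauchy–Schwarz inequality, $\bar K\varphi$ contributes

$$
\prec\omega^6\sqrt F\,e_x(f)\le\omega^{5+3\alpha}e_x(f).
$$

For the contribution of $\varphi$, note that $(f_x-\bar f)^2\lesssim e_x(f)/\omega$. Also, (H1) gives $T_{xa}^2\lesssim|g_{xa}|^4+\omega^{2+4\alpha}T_{xa}$. This contribution is therefore

$$
\prec\omega^8\sum_{a\in A}T_{xa}^2(f_a-\bar f)^2
\lesssim\omega^{5+4\alpha}e_x(f)+\omega^8\sum_{a\in A}|g_{xa}|^4(f_a-f_x)^2 .
$$

All these bounds are predictable quadratic forms in $f$. By Lemma 5(c), their sum over $x\in A$ is $\prec\omega^{3\alpha}\mathcal E_0(f)$. Applying (F) in a basis orthonormal for $\mathcal E_0$ gives

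$$
\sum_{j<k}Z_j(f)\prec\omega^{3\alpha/2}\mathcal E_0(f).
$$

**Step 2: improvement of (H2).** The matrix of $\mathcal E_k$ on $\mathbb R^A$ is $D_k-C_k$, where $D_k=\operatorname{diag}(\Gamma_a\nu_a)$ and $(C_k)_{ab}=\Gamma_a\Gamma_bT_{ab}$. Write the Schur complement of $D_0-C_0$ onto $A$ as $D_0|_A-\widehat C$. By (A.6), (H4) and (H1),

$$
\|C_k-\widehat C\|\prec\omega^{6+\alpha}.
$$

The matrix $D_0-C_0$ is a grounded graph Laplacian. Hence $\widehat C$ has nonnegative entries and row sums $\prec\omega^6$, and entrywise on $A\times A$,

$$
0\le\widehat C-C_0\le C_0(D_0-C_0)^{-1}C_0 .
$$

Lemma 5(b) gives $\|C_0\delta_a\|^2\prec\omega^{18+\theta}$. By Lemma 5(c), the entries of the last matrix are $\prec\omega^{12+\theta}$. It follows that each column of $\widehat C$ has norm $\prec\omega^{9+\theta/2}$.

Fix a site $a$ and put $v_b=\omega^4\sum_{x\in A}T_{ax}T_{xb}$ for $b\in A$. With $T_a=(T_{ax})_{x\in A}$, we obtain

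$$
\|v\|\lesssim\omega^{-6}\|C_kT_a\|
\prec\omega^{3+\theta/2}\|T_a\|_1+\omega^{\alpha}\|T_a\|\prec\omega^{-1+4\alpha}.
$$

Let $U_b=\sum_{j<k}\omega^4T_{ax_j}T_{x_jb}1_{A_j}(b)$, with each term evaluated at step $j$, and let $\bar U$ be its compensator. The last display gives $\|\bar U\|\prec\omega^{-1+4\alpha}$. By (F), $\|U-\bar U\|\prec\omega^2$.

Let $\mathcal M_{ab}$ be the martingale part of $G_{ab}$. For a real martingale $\mathcal M$, the process

$$
\exp\{s\mathcal M-s^2[\mathcal M]/6-s^2\langle\mathcal M\rangle/3\}
$$

is a supermartingale, because $e^{y-y^2/6}\le1+y+y^2/3$ (Delyon, 2009). Apply this to real and imaginary parts, with a union bound over dyadic $\pm s$. For $b\in A_k$ this gives

$$
|\mathcal M_{ab}|^2\prec U_b+\bar U_b+N^{-10}.
$$

Thus $\sum_{b\in A_k}|\mathcal M_{ab}|^4\prec\omega^{-2+8\alpha}$. The accumulated drift obeys the same bound by (A.8), and $G^0$ obeys it by Lemma 5(b). Therefore $F\prec\omega^{-2+8\alpha}$.

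**Step 3: improvement of (H3).** Restrict all vectors and matrices to $A$. The increment of $\omega^4G\circ G$ is $Y_1+Y_2$, where

$$
Y_1=2\omega^4t\operatorname{diag}(\psi)\,G\operatorname{diag}(\psi),\qquad
Y_2=\omega^4t^2(\psi\circ\psi)(\psi\circ\psi)^{\mathsf T}.
$$

Both matrices are symmetric. For a unit vector $y$,

$$
\sum_bT_{xb}|(G^*y)_b|^2\le\sqrt F\,\|G^*y\|\,\|G^*y\|_\infty\prec\omega^{-7}\sqrt F .
$$

Hence $Y_1Y_1^*\prec\omega^5\sqrt F\operatorname{diag}(T_x)$, and the sum of these bounds over $x$ has norm $\prec\omega^{3\alpha}$. The corresponding sum for $Y_2$ is $O(\omega^{16}F\|G\circ G\|^2)=O(\omega^6)$.

The mean increment, multiplied by $|A|$, has norm at most

$$
2\omega^4\|G\circ B\|+C\omega^8\|G\circ G\|^2\prec\omega^{2\alpha}.
$$

Here we used Schur's test, (A.8) and (H3). By (F), $\omega^4\|G\circ G\|\prec\omega^{3\alpha/2}$.

**Step 4: improvement of (H1).** Since $\sum_{x\in A}\omega^4T_{ax}T_{xb}\le\omega^4F$, (F) gives $\mathcal M_{ab}\prec\omega^{1+3\alpha}$.

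Put $\Delta_a=G_{aa}-g_{aa}$ for $a\in A$. By (A.7),

$$
B_{aa}-\sigma^2\{(G\circ G)\Delta\}_a\prec\omega^2 .
$$

On $A$, the matrix $\sigma^2G\circ G$ has $\infty\to\infty$ norm $\prec1$. By (H3) and interpolation, its $p\to p$ norm is $\prec\omega^{2\alpha/p}$ for every fixed $p\ge2$. Let $\Delta^*$ be the largest $p$-norm of $\Delta$ on $A_k$ up to the stopping step. Then

$$
\Delta^*\prec N^{3/p}\omega^{1+3\alpha}+\omega^{2\alpha/p}\Delta^* .
$$

Taking $p=6/(\varepsilon\alpha)$ gives $\Delta^*\prec\omega^{1+5\alpha/2}$. Substituting in (A.7) and (A.8), we find $G_{ab}-g_{ab}\prec\omega^{1+5\alpha/2}$ for all sites $a,b$.

All four conditions have been improved, so stopping has negligible probability.

**Step 5: upper bound.** Apply Lemma 1 with $f=\chi$ on all contacts. Before stopping, the conditional expectation given the first $k$ steps satisfies

$$
\mathbb E_k\mathcal E_{k+1}(\chi)\le\mathcal E_k(\chi)+\frac1{|A|}\sum_{x\in A}|\tau_x|e_x(\chi)
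\le\Big(1+\frac{C\omega^{2\alpha}}{|A|}\Big)\mathcal E_k(\chi).
$$

The product of these factors is at most $2$. The exceptional events contribute negligibly, because $\mathcal E(\chi)\lesssim N^3$ always. It remains to bound $\mathcal E_0(\chi)$.

Up to sign, the bilinear form of $[\chi,H]$ is

$$
\sum_{x\sim y}(\chi_x-\chi_y)\{(u_y-u_x)v_x-u_x(v_y-v_x)\}.
$$

Each term contains one gradient. Let $\mathcal B=\{N/4\le x_1\le3N/4\}$. Using (A.2), (A.3) and $\|G^0\Gamma^{1/2}\|^2\le\|G^0\|\lesssim\omega^{-5}$, we get

$$
\mathcal E_0(\chi)\lesssim N^{-2}\omega^{-5}\sum_{x\in\mathcal B}(\omega^2\nu_x+\Gamma_x).
$$

By Lemmas 4(a) and 5(a), $\nu_x\lesssim\omega$ on $\mathcal B$. Also $\sum_{x\in\mathcal B}\Gamma_x\prec N^3\omega^5$. Hence $\mathcal E_0(\chi)\lesssim N\omega^{-2}$, and (A.4) gives the upper bound.

**Step 6: lower bound.** Now $N\le16\ell$. By Lemma 4(e), there is a deterministic matrix $\Xi$ with $\|\Xi\|\le1$ and $\|\Xi\|_{\rm HS}^2\lesssim N^2\omega^2$ such that

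$$
I(G):=\gamma\omega\operatorname{Re}\operatorname{Tr}(\Xi^*G_{LR})
$$

satisfies $I(g)\gtrsim N^2\omega^2$.

For any two potentials, the resolvent identity and (A.1) give

$$
|I(G)-I(G')|\le\sum_x|V_x-V'_x|\sqrt{\nu_x\nu'_x}.
$$

By Lemma 4(a),

$$
I(G^0)-I(g)\prec\omega\Big(\sum_x|W_x-z|+\omega^2|X|\Big)\prec N^2\omega^{2+\theta}.
$$

Each step of the process changes the mean of $I$ by at most $\max_{x\in A}|\tau_x|\nu_x\prec\omega^{6+2\alpha}$. The total change is $\prec N^3\omega^{6+2\alpha}\lesssim N^2\omega^{2+2\alpha}$. Since $|I|\le N^2$ always, we conclude that $\mathbb EI(G^\sharp)\gtrsim N^2\omega^2$. The Cauchy–Schwarz inequality and (A.4) finish the proof. ∎

#### A.2.3. Proof of (iii)

First let $\omega\ge\omega_1$, where $\omega_1$ is a large constant. Fix $a\in\partial_L$. For $y\ne a$, put $Y=H_{yy}-V_y-i\gamma\omega1_\partial(y)$. Then

$$
YG_{ay}=\sum_{y'\sim y}G_{ay'},\qquad G_{ay}=\frac{B}{Y-\Sigma},
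$$

where the scalars $B$ and $\Sigma$ do not depend on the variables at $y$. We claim that, uniformly in $\Sigma\in\mathbb C$,

$$
\mathbb E|Y-\Sigma|^{-1/2}\lesssim\omega^{-1/2}\,\mathbb E\big[|Y|^{1/2}|Y-\Sigma|^{-1/2}\big].
$$

The contribution of $|Y|\ge\omega$ clearly obeys this bound. If $|Y|<\omega$, then $|\xi_y|\ge m_-/2$, and the density of $\xi_y$ at $v$ is at most $1/|v|$ by (A.9) below. This event contributes $O(\omega^{-1}(\omega+|\Sigma|)^{-1/2})$. The expectation on the right is at least $c(\omega+|\Sigma|)^{-1/2}$, because $|Y|\asymp\omega^2$ with probability at least $1/2$. The claim follows, and so

$$
\mathbb E|G_{ay}|^{1/2}\le C\omega^{-1/2}\max_{y'\sim y}\mathbb E|G_{ay'}|^{1/2}.
$$

These moments are bounded. Indeed, $\gamma\omega|G_{ay}|^2\le|G_{yy}|$, and averaging over $\mu_y$ gives $\mathbb E|G_{yy}|^{1/4}\lesssim\mathbb E\min(\omega,\Omega_y)^{-1/2}\lesssim1$.

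Iterating, and using $|S_{ab}|\le1$, we obtain $\mathbb E\mathcal T\lesssim N^4\omega^{1/2}(C\omega^{-1/2})^{N-1}$. Thus $\int_{\omega_1}^\infty\mathbb E\mathcal T$ is negligible.

Now let $\omega\le\omega_1$. Use the potential $\omega^2(m_x+\zeta_x)$ from Lemma 3(b). Call a site *bad* if its imaginary part is below $\Gamma_{\min}=c\omega^{\beta+3}$. Join two neighbors whenever at least one of them is bad. If $p_0$ is small, counting paths shows that all resulting clusters have diameter at most $\log^2N$, except with negligible probability.

Define $f$ on each cluster as the value of $\chi$ at one of its points. Then $f=1$ on $\partial_L$, $f=0$ on $\partial_R$, and $|\nabla f|\lesssim N^{-1}\log^2N$. Moreover, $[f,H]$ is supported on pairs of good sites. By (A.2) and $\|K\|\le1$,

$$
\mathcal E(f)\lesssim\Gamma_{\min}^{-2}\|[f,H]\|_{\rm HS}^2\lesssim N(\log N)^4\omega^{-2\beta-6}.
$$

Lemma 2 and integration over $[s,\omega_1]$ give the result. ∎

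### A.3. Proof of Corollary 1

The proof of Theorem 2(i) applies with no atoms to remove. The proof of Theorem 2(ii) applies with $\zeta_x=0$ and $X=\emptyset$, since $\sigma^2=\omega^4\operatorname{Var}(m_x)\asymp\omega^4$. Integrate these bounds as in Section A.1. ∎

### A.4. Auxiliary lemmas

**Lemma 1.** *Let $\operatorname{Im}V_x>0$. Delete the contact $x$ by replacing $V_x$ with a real number $V_x+u$, where $uG_{xx}\ne1$. Put $t=u/(1-uG_{xx})$, $\psi=G\delta_x$ and $\varphi_a=\sqrt{\Gamma_a}\,\psi_a(f_a-f_x)$. Then $G'=G+t\psi\psi^{\mathsf T}$, $\|\varphi\|^2=e_x(f)$, and*

$$
\mathcal E'(f)=\mathcal E(f)+\operatorname{Im}(t\,\varphi^{\mathsf T}\bar S\varphi)-|t|^2\Big\{\sum_a\Gamma_aT_{xa}(f_a-f_x)\Big\}^2 .
$$

*Proof.* The first statement is the Sherman–Morrison formula. Subtract a constant from $f$ so that $f_x=0$. By (A.1), both before and after the replacement,

$$
\mathcal E(f)=\sum_{a\ne x}\Gamma_a\nu_af_a^2-\sum_{a,b\ne x}\Gamma_a\Gamma_bT_{ab}f_af_b .
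$$

The change in $\nu_a$ is $\operatorname{Im}(t\psi_a^2)$. The change in $T_{ab}$ is $2\operatorname{Re}(t\bar G_{ab}\psi_a\psi_b)+|t\psi_a\psi_b|^2$. Substitute these and use $\bar S=1-2i\bar K$. ∎

**Lemma 2.** *Given a potential $V^\sharp$, draw $V_x$ independently from $\mathsf C(V_x^\sharp)$. Suppose $G[V]$ exists almost surely. Then $G^\sharp=G[V^\sharp]$ exists, $\mathbb EG_{LR}=G^\sharp_{LR}$, and $\mathbb E\mathcal T\le4\mathcal E^\sharp(f)$ for every $f$ equal to $1$ on $\partial_L$ and $0$ on $\partial_R$.*

*Proof.* Replace the values one at a time. A null vector of an intermediate operator vanishes at all its contacts. It would then also be a null vector of the final operator, so all intermediate inverses exist almost surely.

If $\psi$ vanishes at every contact other than $x$, neither $\mathcal E(f)$ nor $G_{LR}$ changes. Otherwise $\nu_x>\Gamma_x|G_{xx}|^2$, so $\operatorname{Im}(1/G_{xx})<-\Gamma_x$. Then $t$ is a bounded holomorphic function of the new value in the upper half-plane, and it vanishes at $V^\sharp_x$. The Poisson formula gives $\mathbb Et=0$.

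Now apply Lemma 1. At the end only bath contacts remain, and $\mathcal T=4\mathcal E(f)$. ∎

**Lemma 3.** *The law of $\xi$ in (2.1) can be written as $\mathbb E\,\mathsf C(\zeta)$ in each of the following ways.*

*(a) For small $\omega$, we have $|\zeta|\le C$ and $\mathbb P(\operatorname{Im}\zeta>0)\lesssim\omega^{\beta+1}$. The law of $\zeta$ given $\operatorname{Im}\zeta=0$ converges weakly to that of $\mu$ as $\omega\to0$.*

*(b) Given $p_0>0$ and $\omega_1<\infty$, there is $c>0$ such that $\mathbb P(\operatorname{Im}\zeta<c\omega^{\beta+1})\le p_0$ for all $\omega\le\omega_1$.*

*Proof.* Put $R=\Omega^2/(\Omega^2-\omega^2)$. The density of $\xi=\mu R$ is

$$
\rho(v)=\mathbb E\frac{1\{0<v/R<\mu_*\}}{\mu_*|R|}. \tag{A.9}
$$

For $\omega\le\omega_1$, the density of $R$ at $y$ is at least $c\omega^{\beta+1}y^{-2}$ when $|y|\ge2$. Hence

$$
\rho(v)\gtrsim\omega^{\beta+1}/(1+v^2). \tag{A.10}
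$$

(a) For small $\omega$, the density of $1/R$ near zero is $(c_0/2)\omega^{\beta+1}(1-w)^{-(\beta+3)/2}$. Therefore, for a large constant $r_0$,

$$
\rho(v)=\omega^{\beta+1}v^{-2}\Phi(1/v)\qquad(|v|\ge r_0).
$$

Here $\Phi(w)=\sum_{j\ge0}a_jw^j$ is analytic near zero, does not depend on $\omega$, and has $a_0>0$.

Since $|\sin j\vartheta|\le j\sin\vartheta$, the function

$$
k(\vartheta)=2\sum_{j\ge1}a_{j-1}r^{-j}\sin j\vartheta
$$

is nonnegative on $(0,\pi)$ for a large constant $r$. Expanding the Cauchy density shows that $\int_0^\pi\mathsf C(re^{i\vartheta})k(\vartheta)\,d\vartheta$ has density $v^{-2}\Phi(1/v)$ for $|v|>r$, and $r^{-2}\Phi(v/r^2)$ for $|v|<r$.

We check that $\omega^{\beta+1}$ times this density is at most $\rho$. For $r_0\le|v|<r$, we have

$$
|1/v-v/r^2|\le|v|^{-1}\log(r^2/v^2),
$$

so it suffices that $r_0$ exceed the Lipschitz constant of $\log\Phi$. For $|v|<r_0$, use (A.10) and take $r$ large.

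The remaining measure is supported in $[-r,r]$, and we represent it by real $\zeta$. The weak convergence holds because $\xi\to\mu$ in probability.

(b) Fix a small $\eta>0$. Choose $C$ so that $1/C\le|R|\le C$ with probability at least $1-\eta$, for all $\omega\le\omega_1$. Let $\mathcal A$ be the intersection of this event with $\{\eta\le\mu/\mu_*\le1-\eta\}$.

For $s\le1$, the measure $(1-\eta)\mathbb E[1_{\mathcal A}\mathsf C(\xi+is)]$ has density at most $(1-\eta)\rho(v)+C's/(1+v^2)$. To see this, condition on $R$ and treat separately the points inside and outside the interval $R\cdot(0,\mu_*)$. By (A.10), this density is at most $\rho$ when $s=c\omega^{\beta+1}$. Represent the remainder by real $\zeta$. ∎

The last two lemmas use the notation (A.5). Partition $\Lambda$ into a cubical array of boxes $Q$ with sides between $\ell/3$ and $\ell$. Let $f_Q$ be the mean of $f$ on $Q$, and put

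$$
\mathcal D(f)=\omega^6\Big\{\sum_Q\sum_{a\in Q}(f_a-f_Q)^2+\ell^3\sum_{Q\sim Q'}(f_Q-f_{Q'})^2\Big\}.
$$

**Lemma 4.** *Let $d_a=\min(a_1,N+1-a_1)$. For all sufficiently small $\theta>0$, the following hold.*

*(a) $|g_{ab}|\lesssim1$, $\;\omega\lesssim\operatorname{Im}g_{aa}\prec\omega$, and $|g_{aa}-g_*|\lesssim\omega+1/d_a$. If $d_a\ge\omega^\theta\ell$, then $|g_{aa}-g_*|\lesssim\omega^2$.*

*(b) $e^{-C|a_1-l|/\ell}\lesssim\sum_{b:\,b_1=l}|g_{ab}|^2\prec e^{-c|a_1-l|/\ell}$, and $\sum_be^{c|a-b|/\ell}|g_{ab}|^2\prec\ell$.*

*(c) $\omega^2\sum_b|g_{ab}|^4+\omega^4\|g\circ g\|\prec\omega^\theta$.*

*(d) $\mathcal D(f)\prec\omega^{10}\sum_{a,b}|g_{ab}|^2(f_a-f_b)^2$.*

*(e) If $N\le16\ell$, then $\gamma\omega g_{LR}$ has at least $cN^2\omega^2$ singular values larger than $c$.*

*Proof.* Take the Fourier transform in the two periodic directions, with momentum $p$. Define $h$ in the first quadrant, and then $k$ and $r$, by

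$$
h^2=z-\sum_{i=1}^2(2-2\cos p_i),\qquad k=2\arcsin(h/2),\qquad r=\frac{h-\gamma\omega e^{-ik/2}}{h+\gamma\omega e^{ik/2}} .
$$

Solving the one-dimensional equation gives, for $j\le l$,

$$
g_p(j,l)=\frac{ie^{ik(l-j)}\,(1+re^{ik(2j-1)})(1+re^{ik(2N-2l+1)})}{2\sin k\,(1-r^2e^{2ikN})}. \tag{A.11}
$$

Since $\operatorname{Im}z\asymp\omega^5$, we have $|h|^2\gtrsim\omega^5$ and $\operatorname{Im}k\asymp\omega^5/\operatorname{Re}h\gtrsim1/\ell$. For $|p|\ge C\omega$, we have $\operatorname{Im}k\gtrsim|p|$. Also $r=(h-\gamma\omega)/(h+\gamma\omega)+O(\omega)$. Thus $|r|\le1+C\omega$ for all $p$, and $|r|\le1-c$ for $|p|\le c\omega$. As $N\ge\ell$, it follows that

$$
|g_p(j,l)|\lesssim|h|^{-1}e^{-|j-l|\operatorname{Im}k},\qquad
|g_p(j,l)|\gtrsim\omega^{-1}e^{-C|j-l|/\ell}\quad\text{if }|p|\le c\omega .
$$

The second bound proves (e).

The quantity $|h|$ changes by a bounded factor across a momentum cell, so sums may be estimated by integrals. Parseval's identity gives the first statement in (b), and then (A.1) gives the bounds on $\operatorname{Im}g_{aa}$. Direct integration gives

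$$
|g_{ab}|\lesssim\omega+(1+|a_1-b_1|)^{-1}. \tag{A.12}
$$

For the second statement in (b), put $\psi=g\delta_a$ and $\phi_b=e^{c|a-b|/\ell}$. Test the equation with $\phi^2\psi$. Its real and imaginary parts give

$$
\|\phi\nabla\psi\|^2\lesssim\omega^2\|\phi\psi\|^2+1,\qquad
\omega^5\|\phi\psi\|^2\lesssim\operatorname{Im}g_{aa}+c\omega^4\|\phi\psi\|\|\phi\nabla\psi\| .
$$

For small $c$, these imply $\|\phi\psi\|^2\prec\ell$.

*Oscillation.* Expand (A.11) into image terms $ir^ne^{ikL}/(2\sin k)$. The direct term has $n=0$ and $L=|j-l|$. For each $n\ge1$ there are two terms, with $L\ge\max\{|j-l|,(n-1)N\}$.

Consider terms with $L\ge\omega^\theta\ell$. They are negligible unless $L\le\omega^{-\theta}\ell$ and $\operatorname{Re}h\gtrsim\omega^{1+2\theta}$. Insert a smooth cutoff to this convex set of momenta. In the variable $p/\omega$, the phase $\omega^{-1}\operatorname{Re}k$ has Hessian at most $-c$. Each derivative of this phase, or of the normalized amplitude, costs at most $\omega^{-C\theta}$.

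For a uniformly concave phase in two dimensions, the stationary phase estimate bounds the integral by the inverse of the large parameter. The constant is polynomial in finitely many derivatives and does not depend on the linear part of the phase (Alazard, Burq and Zuily, 2017). Here the large parameter is $\omega L$. In the Poisson summation formula at most $\omega^{-C\theta}$ terms matter, and the others are negligible by integration by parts. Hence, for $|a_1-l|\ge\omega^\theta\ell$,

$$
\max_{b:\,b_1=l}|g_{ab}|\lesssim\omega^{4-C\theta},\qquad
\max_{p'}\Big|N^{-2}\sum_pg_p(a_1,l)\,g_{p'-p}(a_1,l)\Big|\lesssim\omega^{3-C\theta}. \tag{A.13}
$$

The second bound uses that a sum of two concave phases is concave.

*Completion of (a) and proof of (c).* On the diagonal, all reflected terms have $L\ge d_a$. They contribute $O(\omega+1/d_a)$, and $O(\omega^{4-C\theta})$ when $d_a\ge\omega^\theta\ell$. The direct term is a Riemann sum for the diagonal resolvent of $\mathbb Z^3$, with error

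$$
O\Big(N^{-1}\int|p||h|^{-3}dp\Big)=O(\omega^{5/2}).
$$

That resolvent has the standard expansion $g_0+i\sqrt z/(4\pi)+O(|z|)=g_*+O(\omega^2)$. This proves (a).

For (c), use (A.12) and (b) on layers within distance $\omega^\theta\ell$ of $a$. Use (A.13) and (b) on the other layers. The second expression in (A.13) is the transverse Fourier transform of $g\circ g$, so Schur's test applies for each $p'$.

*Proof of (d).* Fix layers $j,l$ with $\ell/8\le|j-l|\le4\ell$. Let $c(p)$ be the transverse Fourier transform of $|g_{ab}|^2$ between these layers. It is real by reflection symmetry. In Fourier variables, this pair of layers contributes

$$
\tfrac12\{c(0)+c(p)\}|\hat f_j-\hat f_l|^2+\tfrac12\{c(0)-c(p)\}|\hat f_j+\hat f_l|^2 .
$$

We claim that

$$
1\prec c(0)+c(p),\qquad\min(1,\ell^2|p|^2)\prec c(0)-c(p). \tag{A.14}
$$

By (b), $c(0)\gtrsim1$. If $|p|>\omega^{1/2}$, then $c(p)$ is negligible, because $g_{p'}(j,l)$ is negligible for $|p'|\ge C\omega$.

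Suppose $0<|p|\le\omega^{1/2}$, and fix a small $\eta>0$. Up to a negligible error, the mass $c(0)$ lies on transverse displacements $|y|\le N^\eta\ell$. By (A.13) with arbitrarily small $\theta$, each point carries mass at most $N^\eta\ell^{-2}$. At most $CN^{-3\eta}\ell^2$ of these points satisfy

$$
\operatorname{dist}(p\cdot y,\pi\mathbb Z)\le N^{-5\eta}\min(1,\ell|p|),
$$

so together they carry mass $o(1)$. Hence $\min(1,\ell^2|p|^2)\prec c(0)-|c(p)|$. When $N^\eta\ell|p|\le1$, we also have $c(p)\ge0$. This proves (A.14).

For the flat kernel $\ell^{-2}1\{|y|\le4\ell\}$, the inequalities (A.14) hold in the reverse direction up to constants. So the form in (d) dominates, in the sense of $\prec$, the form of this flat kernel summed over all such pairs of layers and multiplied by $\omega^{10}$. Two points in the same or adjacent boxes have at least $c\ell^3$ common neighbors for the flat kernel. Averaging over these two-step paths bounds $\mathcal D(f)$. ∎

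**Lemma 5.** *There is $\theta\in(0,\min\{1,\beta-2\})$ such that the initial medium of Section A.2.2 has the following properties.*

*(a) $G^0_{ab}-g_{ab}\prec\omega^{1+\theta}$. Moreover, $\|G^0\|\lesssim\omega^{-5}$ except with negligible probability.*

*(b) $\omega^2\sum_b|G^0_{ab}|^4+\omega^4\|G^0\circ G^0\|\prec\omega^\theta$.*

*(c) For $w\in\mathbb C^{A_0}$ and $f\in\mathbb R^{A_0}$, with $f$ extended by zero to the other contacts,*

$$
\Big|\sum_aw_af_a\Big|^2\prec(\omega^{-6}\|w\|^2+\omega^6\|w\|_1^2)\,\mathcal E_0(f),
$$
$$
\omega^8\sum_{a,b\in A_0}|g_{ab}|^4(f_a-f_b)^2\prec\omega^\theta\mathcal E_0(f).
$$

*Proof.* The value of $\theta$ may decrease finitely many times. Put $G^1=G[W]$ and

$$
\|v\|_\Gamma^2=\omega^5\|v\|^2+\omega\|1_\partial v\|^2 .
$$

Since $\operatorname{Im}W\gtrsim\omega^5$, we have $\|G^1\|\lesssim\omega^{-5}$ and $\|G^1v\|_\Gamma^2\lesssim|\langle v,G^1v\rangle|$.

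Lemma 4(a,b) gives $\|(W-z)g\delta_a\|^2\prec\omega^{6+\theta}$. From $G^1-g=G^1(W-z)g$ we obtain, in turn,

$$
\|(G^1-g)\delta_a\|_\Gamma^2\prec\omega^{1+\theta},\qquad\|G^1\delta_a\|^2\prec\ell,\qquad G^1_{ab}-g_{ab}\prec\omega^{1+\theta/2}.
$$

Next we insert the sites of $X$. By Tropp (2008, Theorem 1.1), any Hermitian matrix $B$ indexed by $\Lambda$ satisfies, for $p\ge2\log|\Lambda|$,

$$
(\mathbb E\|1_XB1_X\|^p)^{1/p}\lesssim p\max_{a,b}|B_{ab}|+\sqrt{pq}\max_a\|B\delta_a\|+q\|B\| .
$$

Apply this to the real and imaginary parts of $G^1$, and apply Bernstein's inequality to its columns. Since $\beta>2$,

$$
\|1_XG^11_X\|\prec1+\sqrt{q\ell}+q\omega^{-5}\lesssim\omega^{-2+\theta},\qquad
\|1_XG^1\delta_a\|^2\prec1+q\ell\lesssim\omega^{-1+\theta}.
$$

A Neumann series now gives $G^0-G^1=G^1UG^1$, where $U$ is supported on $X\times X$ and $\|U\|\lesssim\omega^2$. Also $\|G^11_X\|^2\lesssim\omega^{-5}\|1_XG^11_X\|$. These bounds prove (a), together with

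$$
\|(G^0-g)\delta_a\|_\Gamma^2\prec\omega^{1+\theta}. \tag{A.15}
$$

Part (b) follows from (a), (A.15), Lemma 4(c) and Schur's test.

For (c), define $\tilde f=f$ on $A_0$. On $X\cap Q$, let $\tilde f$ be the mean of $f$ over $A_0\cap Q$. We will use the following consequence of the triangle inequality along chains of boxes. Suppose a nonnegative symmetric kernel has range $N^\eta\ell$, row sums at most $\delta\omega^6$ outside $X$, and total row sum at most $\delta\omega^6\ell^3$ on each box. Then its Dirichlet form at $\tilde f$ is at most $CN^{C\eta}\delta\,\mathcal D(\tilde f)$.

By (A.15), Bernstein's inequality and Lemma 4(b,c), this applies with $\delta\prec\omega^\theta$ to each of the kernels

$$
\omega^{10}|G^0_{ab}-g_{ab}|^2,\qquad\omega^{10}|g_{ab}|^21\{a\in X\text{ or }b\in X\},\qquad\omega^8|g_{ab}|^4,
$$

truncated at range $N^\eta\ell$. The tails of $g$ beyond this range are negligible. Combining the first two kernels with Lemma 4(d) and $|G^0_{ab}|^2\ge\frac12|g_{ab}|^2-|G^0_{ab}-g_{ab}|^2$ gives $\mathcal D(\tilde f)\prec\mathcal E_0(f)$. The third kernel then gives the second inequality in (c).

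For a site $a$ in a box that meets $\partial$, Lemma 4(b) and (A.15) give $\sum_{b\in\partial}|G^0_{ab}|^2\gtrsim1$. The bath contacts therefore yield

$$
\mathcal E_0(f)\gtrsim\omega^6\ell^3\sum_{Q\cap\partial\ne\emptyset}\tilde f_Q^2 .
$$

Effective resistances in a three-dimensional cubical grid are uniformly bounded (Lyons and Peres, 2016, Chapter 2). Hence

$$
\max_Q\tilde f_Q^2\prec(\omega^6\ell^3)^{-1}\mathcal E_0(f)=\omega^6\mathcal E_0(f).
$$

Write $f_a=(f_a-\tilde f_Q)+\tilde f_Q$ and apply the Cauchy–Schwarz inequality to the first part. This proves the first inequality in (c). ∎
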